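\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Proposition}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Cc}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\Rs}{\mathcal R}
\newcommand{\hh}{\mathfrak h}
\newcommand{\lf}{\mathfrak l}
\newcommand{\one}{\mathbf 1}
\newcommand{\rad}{{\rm rad}}
\newcommand{\loc}{{\rm loc}}

\title{Uniqueness and Nondegeneracy for Critical-Hardy Fractional Equations by Comparison of Ball Averages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Guo, Wu and Zhang that the fractional nonlinear Schr\"odinger equation with a subcritical or critical Hardy potential has a unique ground state, which is nondegenerate. The key fact is that both the resolvent and the nonlinearity preserve the monotonicity of a quotient of ball averages. The proof needs no oscillation theorem, no continuation argument and no earlier uniqueness theorem. It gives uniqueness among all positive solutions of finite energy in $\R^d$, $d\geq2$.
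\end{abstract}

\section{Introduction and main results}

This paper concerns positive solutions of
\begin{equation}\label{eq}
(-\Delta)^sQ-\tau\Cc_{d,s}|x|^{-2s}Q+Q=Q^{p-1}\ \ \text{in}\ \ \R^d.
\end{equation}
Throughout, $d\geq2$, $0<s<1$, $0\leq\tau\leq1$ and $2<p<2_s^*:=2d/(d-2s)$. The number
$\Cc_{d,s}:=2^{2s}\Gamma(\frac{d+2s}4)^2/\Gamma(\frac{d-2s}4)^2$ is the best constant in Hardy's inequality
\begin{equation}\label{hardy}
\Cc_{d,s}\int_{\R^d}|x|^{-2s}u^2\,dx\leq\|(-\Delta)^{s/2}u\|_2^2,\qquad u\in H^s(\R^d),
\end{equation}
see \cite{FLSe}. At the critical coupling $\tau=1$ the energy space is larger than $H^s(\R^d)$. The ground states then determine the optimizers of a Hardy--Gagliardo--Nirenberg inequality and of its spectral dual \cite{GWZ}.

When $\tau=0$, uniqueness for the local equation ($s=1$) is Kwong's theorem \cite{Kw}. For $0<s<1$, Frank and Lenzmann \cite{FL} and Frank, Lenzmann and Silvestre \cite{FLS} proved uniqueness and nondegeneracy, up to translations, for positive solutions of Morse index one. They derived nondegeneracy from an oscillation theorem for the second radial eigenfunction, and uniqueness from a continuation in $s$ that ends at Kwong's theorem. Frank \cite{Fr11} asked whether every positive solution is a minimizer. In one dimension this is known for certain ranges of exponents \cite{AT,FW,JZZ}, and \cite{JZZ} lists a paper on higher dimensions as in preparation.

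When $\tau>0$, the local equation was treated by Mukherjee, Nam and Nguyen \cite{MNN}, and the fractional equation with $d\geq3$ by Guo, Wu and Zhang \cite{GWZ}. The proof in \cite{GWZ} carries the oscillation theorem of \cite{FLS} over to the singular potential, and analyzes the angular momentum channels separately. It then uses Mosco convergence, the implicit function theorem and a priori bounds to continue each ground state to $\tau=0$, where the uniqueness theorem of \cite{FLS} applies. Our purpose is to give a direct proof, at fixed $s$, $\tau$ and $p$, that uses neither of these two theorems of \cite{FLS}.

\subsection{Main results}

All functions are real valued, and integrals without a domain are over $\R^d$. Put $U(x):=\tau\Cc_{d,s}|x|^{-2s}$ and
\[
\hh[u,v]:=\int\big[(-\Delta)^{s/2}u\,(-\Delta)^{s/2}v-Uuv+uv\big]\,dx,\qquad \hh[u]:=\hh[u,u].
\]
Let $X\subset L^2(\R^d)$ be the completion of $C_c^\infty(\R^d\setminus\{0\})$ for the inner product $\hh$. It equals $H^s(\R^d)$ if $\tau<1$ and contains $H^s(\R^d)$ if $\tau=1$. In both cases it embeds in $L^p(\R^d)$, by (F1) below.

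\begin{Definition}
A positive solution of \eqref{eq} is a nonzero function $0\leq Q\in X$ such that $\hh[Q,\phi]=\int Q^{p-1}\phi$ for all $\phi\in X$. Its linearized operator $L_+$ is the self-adjoint operator in $L^2(\R^d)$ given by the form
\[
\lf[u,v]:=\hh[u,v]-\int Vuv,\qquad V:=(p-1)Q^{p-2},\qquad u,v\in X.
\]
We call $Q$ a ground state if $L_+$ has Morse index one.
\end{Definition}

We first record existence and symmetry. These are known for $d\geq3$ \cite{GWZ}, and short proofs are given in Appendix~\ref{app}.

\begin{Proposition}\label{basic}
\begin{enumerate}
\item[(1)] For $0\leq\tau\leq1$ there is a ground state $Q$ such that
\begin{equation}\label{stable}
\lf[\phi,\phi]\geq0\quad\text{for all }\phi\in X\text{ with }\hh[Q,\phi]=0.
\end{equation}
\item[(2)] For $0<\tau\leq1$, every positive solution is radial, strictly decreasing in $|x|$, and integrable.
\end{enumerate}
\end{Proposition}

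The main result is the following.

\begin{Theorem}\label{main}
Let $d\geq2$, $0<s<1$, $0<\tau\leq1$ and $2<p<2_s^*$. Then \eqref{eq} has exactly one positive solution $Q\in X$. It is a ground state, and $\ker L_+=\{0\}$.
\end{Theorem}

This contains the main theorem of \cite{GWZ}, Theorem 1.2 there, which asserts uniqueness among ground states and nondegeneracy for $d\geq3$. The proof has three steps.

In the first step we compare radial functions through their averages $\bar f(r)$ over the balls $B_r=\{|x|<r\}$. We write $f\succeq g$ if $\bar f/\bar g$ is nonincreasing. Positive solutions are the fixed points of
\[
Tu:=\big((-\Delta)^s-U+1\big)^{-1}u^{p-1},
\]
and we show that $T$ preserves $\succeq$. For the power this is a convexity inequality. For the resolvent it follows from a maximum principle at two points (Proposition~\ref{key}), which is the main new ingredient.

The second step is nondegeneracy. Let $\theta:=d(p-2)/(2sp)\in(0,1)$. The Pohozaev identity and the layer cake formula show that
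\begin{equation}\label{cheb}
z\succeq Q\quad\Longrightarrow\quad\int Qz\leq(1-\theta)\int Q^{p-1}z,
\end{equation}
with equality only for multiples of $Q$. Both sides vanish on $\ker L_+$, while by the first step a nontrivial radial kernel would contain a nonzero $z\succeq Q$. Nonradial zero modes are excluded all at once by Schur's test.

The third step is uniqueness. By \eqref{cheb}, two comparable positive solutions are equal. Given any two positive solutions, the functions lying below both for $\succeq$ form a $T$-invariant set. Minimizing the energy on this set gives a solution comparable with both, so the two coincide.

The third step does not need $\tau>0$. It therefore also answers Frank's question for $d\geq2$.

\begin{Corollary}\label{cor}
Let $d\geq2$, $0<s<1$ and $2<p<2_s^*$. Then $(-\Delta)^sQ+Q=Q^{p-1}$ has exactly one positive solution in $H^s(\R^d)$, up to translations.
\end{Corollary}

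Several ingredients come from earlier work. In probability, $\succeq$ is known as the reversed hazard rate order \cite{SS}, and Markov processes that preserve it are studied in \cite{BM}. Ferone and Volzone \cite{FV} used the fact that ball averages solve a fractional equation in dimension $d+2$ to compare mass concentrations. Monotone pointwise quotients of two solutions are familiar from ODE uniqueness proofs \cite{KT,SW}. Fan, Li and Zhang \cite{FLZ} combine a monotone quotient $z/Q$ with the dilation identity to prove nondegeneracy for the Choquard equation. The use of orthogonality to $Q$ and $Q^{p-1}$ follows \cite{CGNT,FL,FLS}, and our cone argument is of Krein--Rutman type. The observation that $-\partial_1Q$ is a strict supersolution is taken from \cite{GWZ}.

Section~\ref{sec2} proves that the order is preserved. Section~\ref{sec3} proves nondegeneracy. Section~\ref{sec4} proves uniqueness and completes the proofs of Theorem~\ref{main} and Corollary~\ref{cor}. Appendix~\ref{app} proves Proposition~\ref{basic}.

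\section{Comparison of Ball Averages}\label{sec2}

In this section we prove that the resolvent and the nonlinearity preserve $\succeq$. Besides \eqref{hardy}, and the rearrangement inequalities recalled in the appendix, the proof of Theorem~\ref{main} quotes four linear facts.

\begin{enumerate}
\item[(F1)] $X$ embeds continuously in $H^t(\R^d)$ for $0<t<s$ \cite[Theorem 1.2]{Fr09}. Hence $\|u\|_p^2\leq\varepsilon\hh[u]+C_\varepsilon\|u\|_2^2$ for every $\varepsilon>0$, so that $\lf$ is closed and bounded below. Moreover, the radial subspace $X_\rad$ embeds compactly in $L^p(\R^d)$ \cite{Li}.
\item[(F2)] The operator $((-\Delta)^s+1)^{-1}$ is convolution with a positive, radial, strictly decreasing function $G$. One has $\int G=1$ and $G\in L^q$ for $1\leq q<d/(d-2s)$ \cite[Lemma C.1]{FLS}. We write $Gf:=G*f$.
\item[(F3)] The function $\Psi(x):=|x|^{-(d-2s)/2}$ satisfies $(-\Delta)^s\Psi=\Cc_{d,s}|x|^{-2s}\Psi$ in distributions. This is the formula for the Fourier transform of a power \cite[Theorem 5.9]{LL}.
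\item[(F4)] Let $m\in L^1(\R^n,(1+|y|)^{-n-2s}dy)$ satisfy $(-\Delta)^sm=F$ in distributions, with $m$ and $F$ H\"older continuous near $y_0$. Then, by interior Schauder regularity \cite[Section 2]{Si},
\[
F(y_0)=c_{n,s}\,{\rm p.v.}\!\int_{\R^n}\frac{m(y_0)-m(y)}{|y_0-y|^{n+2s}}\,dy,\qquad c_{n,s}>0.
\]
\end{enumerate}

Let $\D$ be the set of strictly positive, radial, nonincreasing functions in $L^1_\loc(\R^d)$. Let $p':=p/(p-1)$. For $f\in L^{p'}$, define $\Rs f=\Rs_\tau f\in X$ by
\[
\hh[\Rs f,\phi]=\int f\phi,\qquad\phi\in X.
\]

\begin{Lemma}\label{series}
For $0\leq f\in L^{p'}$ we have
\begin{equation}\label{neumann}
\Rs f=\sum_{k\geq0}(GU)^kGf\quad\text{a.e.}
\end{equation}
In particular, $\Rs f=G(U\Rs f+f)$, $\Rs$ maps $\D\cap L^{p'}$ into $\D$, and $\Rs_\tau f\uparrow\Rs_1f$ as $\tau\uparrow1$.
\end{Lemma}

\begin{proof}
If $\tau<1$, then $GU$ has norm at most $\tau$ on $H^s$ by \eqref{hardy}, and \eqref{neumann} is the Neumann series. As $\tau\uparrow1$, the functions $u_\tau:=\Rs_\tau f$ therefore increase to the sum of the series with $\tau=1$. Indicating the coupling by a subscript, we have
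\[
\hh_1[u_\tau]\leq\hh_\tau[u_\tau]=\int fu_\tau\leq C\|f\|_{p'}\hh_1[u_\tau]^{1/2}.
\]
So $u_\tau$ also converges weakly for $\hh_1$, and testing with $C_c^\infty(\R^d\setminus\{0\})$ identifies the limit as $\Rs_1f$. Finally, products and convolutions of nonnegative radial nonincreasing functions are radial and nonincreasing.
\end{proof}

For radial $f\in L^1_\loc(\R^d)$ and $g\in\D$, set
\[
\bar f(r):=\frac1{|B_r|}\int_{B_r}f,\qquad f\succeq g\ \ :\Longleftrightarrow\ \ \bar f/\bar g\ \text{ is nonincreasing on }(0,\infty).
\]
Here $f$ may change sign. The relation is unaffected if $f$ or $g$ is multiplied by a positive constant, or if a multiple of $g$ is added to $f$. Differentiating the locally absolutely continuous function $\int_{B_r}f\big/\int_{B_r}g$ shows that
\begin{equation}\label{crit}
f\succeq g\quad\Longleftrightarrow\quad\frac{f(r)}{g(r)}\leq\frac{\bar f(r)}{\bar g(r)}\ \text{ for a.e. }r>0.
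\end{equation}

\begin{Lemma}\label{power}
Let $f\in L^p_\rad$ and $g\in\D\cap L^p$ satisfy $f\succeq g$. Then $g^{p-2}f\succeq g^{p-1}$. If $f\geq0$, then also $f^{p-1}\succeq g^{p-1}$.
\end{Lemma}

\begin{proof}
Fix $r$ at which the inequality in \eqref{crit} holds, and put $t:=f(r)/g(r)$. Then $\int_{B_\rho}(f-tg)\geq0$ for all $\rho\leq r$. Since $g^{p-2}\one_{B_r}$ is a superposition of indicator functions of such balls, we get
\[
\int_{B_r}g^{p-2}(f-tg)\geq0.
\]
If $f\geq0$, convexity then gives
\[
\int_{B_r}\big(f^{p-1}-t^{p-1}g^{p-1}\big)\geq(p-1)t^{p-2}\int_{B_r}g^{p-2}(f-tg)\geq0.
\]
These two inequalities are the criterion \eqref{crit} for the two assertions.
\end{proof}

We next compute how $H:=(-\Delta)^s-U+1$ acts on ball averages. For $0\leq t<1$, a unit vector $e\in\R^{d+2}$, and $r\neq\rho$, define
\begin{align*}
\Phi(t)&:=c_{d+2,s}\int_{\mathbb S^{d+1}}|e-t\omega|^{-d-2-2s}\,d\omega,\\
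J(r,\rho)&:=\frac{\rho^{d+1}}{\max\{r,\rho\}^{d+2+2s}}\,\Phi\Big(\frac{\min\{r,\rho\}}{\max\{r,\rho\}}\Big)+\Big(\frac\rho r\Big)^d|U'(\rho)|\,\one_{\{\rho<r\}}.
\end{align*}
The function $y\mapsto|e-y|^{-d-2-2s}$ is subharmonic in the unit ball of $\R^{d+2}$, so $\Phi$ is nondecreasing. Consequently, for fixed $\rho$,
\begin{equation}\label{Jmono}
\begin{aligned}
&r\mapsto J(r,\rho)&&\text{is nondecreasing on }(0,\rho),\\
&r\mapsto r^dJ(r,\rho)&&\text{is nonincreasing on }(\rho,\infty).
\end{aligned}
\end{equation}

\begin{Lemma}\label{lift}
Let $w\in H^s_\rad(\R^d)+\R\Psi$ satisfy $Hw=F$ in distributions, where $F$ belongs to $L^1_\loc(\R^d)\cap L^{p'}_\loc(\R^d\setminus\{0\})$. If $\bar w(r)=0$ and $\bar w$ does not change sign near $r$, then
\[
\bar F(r)=-\int_0^\infty J(r,\rho)\,\bar w(\rho)\,d\rho,
\]
and the integral converges absolutely.
\end{Lemma}

\begin{proof}
We have $(-\Delta)^sw=E:=F+Uw-w$. Both $w$ and $E$ lie in $L^1_\loc(\R^d)\cap L^{p'}_\loc(\R^d\setminus\{0\})$, where we use \eqref{hardy} for $Uw$. So $\bar w$ and $\bar E$ are locally H\"older continuous on $(0,\infty)$.

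Let $\pi:\R^{d+2}\to\R^d$ be the coordinate projection. Then $w\circ\pi$ is integrable against $(1+|y|)^{-d-2-2s}$. Integrating out two variables of a test function commutes with $(-\Delta)^s$, as the Fourier transform shows. Hence $(-\Delta)^s(w\circ\pi)=E\circ\pi$ in $\R^{d+2}$. By Archimedes' theorem, $\pi$ carries the uniform probability measure on the sphere $\{|y|=r\}$ to the uniform probability measure on $B_r$. Averaging over the rotations of $\R^{d+2}$ therefore gives
\[
(-\Delta)^s\big[\bar w(|y|)\big]=\bar E(|y|)\quad\text{in }\R^{d+2}.
\]
Now (F4) and $\bar w(r)=0$ yield
\[
\bar F(r)+\overline{Uw}(r)=-c_{d+2,s}\int_{\R^{d+2}}\frac{\bar w(|y|)}{|re-y|^{d+2+2s}}\,dy.
\]
The integral converges absolutely, since its integrand has one sign near $re$. In polar coordinates it produces the first term of $J$. The second term comes from writing $U(x)=U(r)+\int_{|x|}^r|U'(\rho)|\,d\rho$ in $B_r$, which by Fubini's theorem gives
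\[
\overline{Uw}(r)=\int_0^r\Big(\frac\rho r\Big)^d|U'(\rho)|\,\bar w(\rho)\,d\rho.\qedhere
\]
\end{proof}

\begin{Proposition}\label{key}
Let $0\leq\tau\leq1$, $f\in L^{p'}_\rad$ and $g\in\D\cap L^{p'}$. If $f\succeq g$, then $\Rs f\succeq\Rs g$.
\end{Proposition}

\begin{proof}
By Lemma~\ref{series}, applied to $f_\pm$ and $g$, the case $\tau=1$ follows by letting $\tau\uparrow1$. So let $\tau<1$, and put $u:=\Rs f$ and $v:=\Rs g\in\D$. These functions belong to $H^s\subset L^2\cap L^{2_s^*}$. By H\"older's inequality, $\bar u$ and $\bar v$ are $o(r^{-(d-2s)/2})$, that is $o(\bar\Psi)$, both as $r\to0$ and as $r\to\infty$. Hence, for $\varepsilon>0$, the continuous functions
\[
h_\pm:=\frac{\bar u\pm\varepsilon\bar\Psi}{\bar v}
\]
tend to $\pm\infty$ at both ends of $(0,\infty)$.

Suppose that $\bar u/\bar v$ is not nonincreasing. For small $\varepsilon$, the function $h_-(b)-h_+(a)$ then attains a positive maximum on $\{0<a\leq b<\infty\}$. Fix a maximum point $(a,b)$. Since $h_-<h_+$, we have $a<b$. Put
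\[
\alpha:=h_+(a)<\beta:=h_-(b),\qquad w_1:=u-\alpha v+\varepsilon\Psi,\qquad w_2:=u-\beta v-\varepsilon\Psi.
\]
By maximality, $h_+\geq\alpha$ on $(0,b]$ and $h_-\leq\beta$ on $[a,\infty)$. Thus $\bar w_1(a)=\bar w_2(b)=0$, and
\[
\bar w_1\geq0\ \text{ on }(0,b],\qquad\bar w_2\leq0\ \text{ on }[a,\infty),\qquad\bar w_1\geq\bar w_2\ \text{ on }(0,\infty).
\]

Since $g\in\D$, the function $\bar g(r)$ is nonincreasing and $r^d\bar g(r)$ is nondecreasing. By \eqref{Jmono}, the kernel $j(r,\rho):=J(r,\rho)/\bar g(r)$ is therefore nondecreasing in $r$ for $r<\rho$, and nonincreasing in $r$ for $r>\rho$. It follows that
\[
\begin{aligned}
j(a,\rho)\bar w_1(\rho)&\geq j(b,\rho)\bar w_1(\rho)\geq j(b,\rho)\bar w_2(\rho)&&\text{if }\rho<a,\\
j(a,\rho)\bar w_1(\rho)&\geq0\geq j(b,\rho)\bar w_2(\rho)&&\text{if }a<\rho<b,\\
j(a,\rho)\bar w_1(\rho)&\geq j(a,\rho)\bar w_2(\rho)\geq j(b,\rho)\bar w_2(\rho)&&\text{if }\rho>b.
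\end{aligned}
\]
By (F3) we have $H\Psi\geq0$, so $Hw_1\geq f-\alpha g$ and $Hw_2\leq f-\beta g$. Lemma~\ref{lift} now gives
\[
\frac{\bar f(a)}{\bar g(a)}-\alpha\leq-\int_0^\infty j(a,\rho)\bar w_1(\rho)\,d\rho\leq-\int_0^\infty j(b,\rho)\bar w_2(\rho)\,d\rho\leq\frac{\bar f(b)}{\bar g(b)}-\beta.
\]
Since $f\succeq g$ and $a<b$, this forces $\beta\leq\alpha$, a contradiction.
\end{proof}

The same argument for the pointwise quotient $u/v$ would require $r^{d+2s}g(r)$ to be nondecreasing. After averaging it is enough that $r^d\bar g(r)$ be nondecreasing, which is automatic. This is the reason for using ball averages.

\section{Nondegeneracy of Ground States}\label{sec3}

In this section $0\leq\tau\leq1$, and $Q$ is a radial, strictly decreasing positive solution. We first derive the dilation identities. Difference quotients allow us to do so without separating the kinetic and Hardy energies.

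\begin{Lemma}\label{dil}
We have $\int Q^2=(1-\theta)\int Q^p$. Every $z\in\ker L_+$ satisfies $\int Qz=\int Q^{p-1}z=0$.
\end{Lemma}

\begin{proof}
For $\lambda>1$ put $Q_\lambda(x):=Q(\lambda x)$ and $\psi_\lambda:=(Q-Q_\lambda)/(\lambda-1)>0$. Since $(-\Delta)^s-U$ is homogeneous of order $2s$, we have $Q_\lambda\in X$ and $((-\Delta)^s-U)Q_\lambda=\lambda^{2s}(Q_\lambda^{p-1}-Q_\lambda)$ weakly. Hence
\begin{equation}\label{dq}
\hh[\psi_\lambda,\phi]=\int V_\lambda\psi_\lambda\phi+\frac{\lambda^{2s}-1}{\lambda-1}\int\big(Q_\lambda-Q_\lambda^{p-1}\big)\phi,\qquad\phi\in X,
\end{equation}
where $V_\lambda:=(Q^{p-1}-Q_\lambda^{p-1})/(Q-Q_\lambda)\in[0,V]$. As $\lambda\downarrow1$, dominated convergence gives $Q_\lambda\to Q$ in $L^2\cap L^p$ and $V_\lambda\to V$ in $L^{p/(p-2)}$. By convexity of $t^p$,
\begin{equation}\label{conv}
p\int Q_\lambda^{p-1}\psi_\lambda\leq\frac{1-\lambda^{-d}}{\lambda-1}\int Q^p\leq p\int Q^{p-1}\psi_\lambda.
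\end{equation}

Suppose that $\hh[\psi_\lambda]\to\infty$ along a sequence $\lambda\downarrow1$. By (F1), a subsequence of $\psi_\lambda/\hh[\psi_\lambda]^{1/2}$ converges in $L^p$ to some $\eta\geq0$. Then \eqref{dq} with $\phi=\psi_\lambda$ gives $\int V\eta^2=1$, whereas \eqref{conv} gives $\int Q^{p-1}\eta=0$. This is impossible.

So along a sequence $\lambda\downarrow1$, the functions $\psi_\lambda$ converge to some $\psi$, weakly in $X$ and strongly in $L^p$. By \eqref{dq} and \eqref{conv},
\[
\lf[\psi,\phi]=2s\int\big(Q-Q^{p-1}\big)\phi,\qquad\int Q^{p-1}\psi=\frac dp\int Q^p.
\]
The equation itself gives $\lf[Q,\phi]=-(p-2)\int Q^{p-1}\phi$. Computing $\lf[\psi,Q]$ in both ways proves the first assertion. Taking $\phi=z$ proves the second.
\end{proof}

\begin{Lemma}\label{strict}
If $z\in X_\rad$ and $z\succeq Q$, then $\int Qz\leq(1-\theta)\int Q^{p-1}z$. Equality holds only if $z\in\R Q$.
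\end{Lemma}

\begin{proof}
By Lemma~\ref{dil}, adding a multiple of $Q$ to $z$ changes both sides by the same amount. So we may assume that $\int Qz=0$ and $z\neq0$, and we must show that $\int Q^{p-1}z>0$.

Since $Q$ is strictly decreasing, the set $\{Q>t\}$ is a ball whose radius decreases continuously from $\infty$ to $0$ as $t$ runs through $(0,\sup Q)$. Hence $Z(t):=\int_{\{Q>t\}}z$ is continuous and not identically zero. It takes both signs, because $\int_0^\infty Z\,dt=\int Qz=0$. Moreover, $Z(t)\big/\int_{\{Q>t\}}Q$ is nondecreasing on $(0,\sup Q)$, because $z\succeq Q$. So there is $t_0>0$ with $(t-t_0)Z(t)\geq0$ for all $t>0$, and
\[
\int Q^{p-1}z=(p-1)\int_0^\infty\big(t^{p-2}-t_0^{p-2}\big)Z(t)\,dt>0.\qedhere
\]
\end{proof}

\begin{Proposition}\label{radial}
If $Q$ satisfies \eqref{stable}, then $\ker L_+$ contains no nonzero radial function.
\end{Proposition}

\begin{proof}
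The operator $K\phi:=\Rs(V\phi)$ satisfies $\hh[K\phi,\chi]=\int V\phi\chi$. So it is bounded, self-adjoint and nonnegative on the Hilbert space $(X_\rad,\hh)$, and $\ker(1-K)=\ker L_+\cap X_\rad$. Since $KQ=(p-1)Q$, the orthogonal complement $Y$ of $Q$ is invariant under $K$ and contains $\ker(1-K)$. By \eqref{stable}, $0\leq K\leq1$ on $Y$. Thus $K^n$ converges strongly on $Y$ to the orthogonal projection $\Pi$ onto $\ker(1-K)$.

Let $\phi\in Y$ satisfy $\phi\succeq Q$. Lemma~\ref{power} and Proposition~\ref{key} give $K^n\phi\succeq Q$ for all $n$, and therefore $\Pi\phi\succeq Q$. By Lemma~\ref{dil}, equality holds in Lemma~\ref{strict} for $\Pi\phi$. Hence $\Pi\phi\in\R Q\cap Y=\{0\}$.

A radial $z\in\ker L_+$ is thus orthogonal to all such $\phi$ and to $Q$. So it is orthogonal to every $\phi\in X_\rad$ with $\phi\succeq Q$. Since $Q^{p-1}\one_{B_r}\succeq Q^{p-1}$, Proposition~\ref{key} allows the choice $\phi=\Rs(Q^{p-1}\one_{B_r})$. This gives $\int_{B_r}Q^{p-1}z=0$ for every $r>0$, and so $z=0$.
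\end{proof}

\subsection{Nonradial zero modes}

\begin{Proposition}\label{nonradial}
If $\tau>0$, then every element of $\ker L_+$ is radial.
\end{Proposition}

\begin{proof}
Reflections generate $O(d)$ and preserve $\ker L_+$. After a rotation, it therefore suffices to show that any $z\in\ker L_+$ which is odd in $x_1$ vanishes.

Let $\Sigma_0:=\{x_1>0\}$, and let $y^0$ be the reflection of $y$ in $\partial\Sigma_0$. On odd functions, $G$ acts as the integral operator $G_0$ on $\Sigma_0$ with the symmetric kernel $G(x-y)-G(x-y^0)>0$. The operator $S:=\sum_{k\geq0}(G_0U)^kG_0$ has a symmetric kernel $S(x,y)\in(0,\infty]$. Since $z=\Rs(Vz)$, formula \eqref{neumann} gives
\[
|z|\leq S(V|z|)\quad\text{a.e. in }\Sigma_0.
\]

By Lemma~\ref{series}, $Q=GF$ with $F:=UQ+Q^{p-1}$. Hence, for $t>0$,
\[
Q(\cdot-te_1)-Q(\cdot+te_1)=G_0\big[F(\cdot-te_1)-F(\cdot+te_1)\big]\quad\text{a.e. in }\Sigma_0.
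\]
Both $Q$ and $F$ are radial and decreasing. So the bracket is nonnegative on $\Sigma_0$, and both functions are differentiable almost everywhere. Let $\varphi:=-\partial_1Q\geq0$ be the pointwise derivative. Dividing by $2t$ and applying Fatou's lemma along a sequence $t\downarrow0$, we obtain
\[
\varphi\geq G_0(U\varphi+V\varphi+\xi),\qquad\xi:=-Q\,\partial_1U>0\ \text{ in }\Sigma_0.
\]
Iteration gives $\varphi\geq S(V\varphi+\xi)$. Thus $0\leq S(V\varphi)<\varphi<\infty$ a.e. in $\Sigma_0$. Now use
\[
2|z(x)z(y)|\leq z(x)^2\frac{\varphi(y)}{\varphi(x)}+z(y)^2\frac{\varphi(x)}{\varphi(y)}
\]
and the symmetry of $S$. If $z\neq0$, we reach the contradiction
\[
\int_{\Sigma_0}Vz^2\leq\int_{\Sigma_0}V|z|\,S(V|z|)\leq\int_{\Sigma_0}Vz^2\,\frac{S(V\varphi)}{\varphi}<\int_{\Sigma_0}Vz^2<\infty.\qedhere
\]
\end{proof}

\section{Uniqueness of Positive Solutions and an Application}\label{sec4}

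This section uses Lemma~\ref{strict}, but neither nondegeneracy nor the Morse index. We first show that any two solutions are comparable with a third.

\begin{Proposition}\label{below}
Let $0\leq\tau\leq1$, and let $Q_1,Q_2\in\D\cap L^1$ be positive solutions. Then there is a positive solution $Q\in\D$ with $Q_1\succeq Q$ and $Q_2\succeq Q$.
\end{Proposition}

\begin{proof}
Put
\[
\mathcal M:=\{w\in\D\cap L^p:\ Q_1\succeq w,\ Q_2\succeq w\},\qquad Tw:=\Rs(w^{p-1}).
\]
Since $TQ_i=Q_i$, Lemma~\ref{power} and Proposition~\ref{key} show that $T$ maps $\mathcal M$ into $\mathcal M\cap X$.

We check that $\mathcal M$ is not empty. As $Q_i$ is nonincreasing and integrable, $r^dQ_i(r)\to0$ as $r\to\infty$. So there is $r_0$ such that $Q_i/\bar Q_i\leq1/2$ for $r>r_0$, while $Q_i/\bar Q_i\leq1$ everywhere. The function $w_0:=\min\{1,(r_0/|x|)^{d/2}\}$ lies in $\D\cap L^p$. It satisfies $w_0/\bar w_0=1$ for $r\leq r_0$ and $w_0/\bar w_0\geq1/2$ for $r>r_0$. By \eqref{crit}, $w_0\in\mathcal M$, and hence $Tw_0\in\mathcal M\cap X$.

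Now let
\[
\nu:=\inf\big\{\hh[w]:\ w\in\mathcal M\cap X,\ \|w\|_p=1\big\}\in(0,\infty).
\]
By (F1), a minimizing sequence has a subsequence that converges weakly in $X$ and strongly in $L^p$. The limit $w$ is nonnegative, radial and nonincreasing, $\|w\|_p=1$, and $\bar w/\bar Q_i$ is positive and nondecreasing. In particular $\int_{B_r}w$ is strictly increasing in $r$, so $w>0$. Thus $w\in\mathcal M$ and $\hh[w]=\nu$.

The function $v:=Tw$ lies in $\mathcal M\cap X$, as do its positive multiples. Therefore
\[
\hh[v,w]=\int w^p=1,\qquad\hh[v]=\int w^{p-1}v\leq\|v\|_p\leq\big(\hh[v]/\nu\big)^{1/2}.
\]
Hence $\hh[v]\leq1/\nu$, and $\hh[w-\nu v]\leq\nu-2\nu+\nu=0$. So $w=\nu Tw$, and $Q:=\nu^{1/(p-2)}w$ is the required solution.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Let $Q_1$ and $Q_2$ be positive solutions. By Proposition~\ref{basic}(2) they belong to $\D\cap L^1$. Let $Q$ be given by Proposition~\ref{below}. All three solutions are strictly decreasing, again by Proposition~\ref{basic}(2). For $i=1,2$ we have $Q_i\succeq Q$, and hence $-Q\succeq Q_i$. Apply Lemma~\ref{strict} first to the solution $Q$ with $z=Q_i$, and then to the solution $Q_i$ with $z=-Q$. Since $\int Q^{p-1}Q_i=\hh[Q,Q_i]=\int Q_i^{p-1}Q$, we get
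\[
\int QQ_i\leq(1-\theta)\,\hh[Q,Q_i]\leq\int QQ_i.
\]
So equality holds, and $Q_i$ is a multiple of $Q$. Equation \eqref{eq} forces the multiple to be $1$. Therefore $Q_1=Q=Q_2$.

The ground state of Proposition~\ref{basic}(1) is thus the only positive solution. It satisfies \eqref{stable}, so Propositions~\ref{radial} and~\ref{nonradial} give $\ker L_+=\{0\}$.\qed

\subsection{Application to the equation without potential}

\begin{proof}[Proof of Corollary~\ref{cor}]
Existence is Proposition~\ref{basic}(1). The uniqueness proof above uses $\tau>0$ only through Proposition~\ref{basic}(2). For $\tau=0$, every positive solution is radial and strictly decreasing about some point, and is $O(|x|^{-d-2s})$ at infinity \cite[Proposition 3.1]{FLS}. Translate two given solutions so that both are centered at the origin. The solution $Q\in\D$ of Proposition~\ref{below} is centered there too, and the same argument applies.
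\end{proof}

\appendix
\section{Existence and Symmetry}\label{app}

This appendix uses only (F1), (F2), Lemma~\ref{series} and rearrangement.

\begin{proof}[Proof of Proposition~\ref{basic}(1)]
We minimize $\hh[u]$ over $u\in X$ with $\|u\|_p=1$. Take a minimizing sequence in $C_c^\infty(\R^d\setminus\{0\})$, and replace each term by the symmetric decreasing rearrangement of its modulus. This preserves the $L^2$ and $L^p$ norms, does not increase $\|(-\Delta)^{s/2}u\|_2$ \cite{AL}, and does not decrease $\int Uu^2$ \cite[Theorem 3.4]{LL}. By (F1) we obtain a nonnegative minimizer, and a multiple $Q$ of it is a positive solution.

If $\hh[Q,\phi]=\int Q^{p-1}\phi=0$, then
\[
\frac{\hh[Q+t\phi]}{\|Q+t\phi\|_p^2}=\frac{\hh[Q]+t^2\,\lf[\phi,\phi]}{\|Q\|_p^2}+o(t^2)\quad\text{as }t\to0,
\]
which proves \eqref{stable}. So $\lf$ is nonnegative on a hyperplane of $X$, while $\lf[Q,Q]=-(p-2)\int Q^p<0$. Hence the Morse index is one.
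\end{proof}

\begin{proof}[Proof of Proposition~\ref{basic}(2)]
We use moving planes in the integral form of Chen, Li and Ou \cite{CLO}. By Lemma~\ref{series}, $Q=GF>0$ with $F:=UQ+Q^{p-1}$. We take $GF$ as the representative of $Q$. Fix a unit vector $e$. For $\lambda>0$ let $\Sigma_\lambda:=\{x\cdot e>\lambda\}$, let $x^\lambda$ be the reflection of $x$ in $\partial\Sigma_\lambda$, and write $f^\lambda(x):=f(x^\lambda)$. At every $x\in\Sigma_\lambda$ where $Q$ and $Q^\lambda$ are finite,
\begin{equation}\label{refl}
Q^\lambda(x)-Q(x)=\int_{\Sigma_\lambda}\big[G(x-y)-G(x-y^\lambda)\big]\big(F^\lambda-F\big)(y)\,dy.
\end{equation}
The square bracket is positive and at most $G(x-y)$.

Put $w_\lambda:=(Q-Q^\lambda)_+\one_{\Sigma_\lambda}$, $E_\lambda:=\{w_\lambda>0\}$ and $m:=p/(p-2)$. On $\Sigma_\lambda$ we have $U<U^\lambda$, and so $F-F^\lambda\leq(U+V)w_\lambda$. By \eqref{refl} and the inequalities of Young and H\"older,
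\begin{equation}\label{small}
\|w_\lambda\|_p\leq\big\|G\big((U+V)w_\lambda\big)\big\|_p\leq\|G\|_{p/2}\,\|U+V\|_{L^m(E_\lambda)}\,\|w_\lambda\|_p.
\end{equation}
Since $p<2_s^*$, we have $G\in L^{p/2}$ and $U+V\in L^m(\R^d\setminus B_\delta)$ for every $\delta>0$.

By \eqref{small}, the set $\Lambda:=\{\lambda>0:w_\lambda=0\text{ a.e.}\}$ contains all large $\lambda$. It is closed in $(0,\infty)$, because $\lambda\mapsto Q^\lambda$ is continuous in $L^p$. It is also open. Indeed, if $\mu\in\Lambda$, then $F^\mu>F$ a.e. in $\Sigma_\mu$, and \eqref{refl} gives $Q^\mu>Q$ at every point of $\Sigma_\mu$ where both are finite. Hence $|E_\lambda\cap B_r|\to0$ as $\lambda\to\mu$, for every $r$. So $\|U+V\|_{L^m(E_\lambda)}\to0$, and \eqref{small} gives $w_\lambda=0$ for $\lambda$ near $\mu$.

Thus $\Lambda=(0,\infty)$ for every $e$. Reflecting in the hyperplane that bisects $x$ and $y$, we find that $Q(x)>Q(y)$ whenever $|x|<|y|$ and both values are finite. The finite values of $Q$ on different spheres $\{|x|=r\}$ then span intervals with disjoint interiors, and all but countably many of these intervals are points. So $Q$ agrees a.e. with a strictly decreasing function of $|x|$.

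Finally, choose $r_0$ such that $U+Q^{p-2}\leq1/2$ outside $B_{r_0}$. The function $F_0:=F\one_{B_{r_0}}$ is integrable, because $GF$ is finite somewhere and $G$ is bounded away from zero on bounded sets. We have $Q\leq GF_0+\frac12GQ$. Iterating, and using $Q\in L^2$ and $\int G=1$, we obtain $Q\leq\sum_{k\geq0}2^{-k}G^{k+1}F_0\in L^1$.
\end{proof}

\end{document}
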